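\documentclass[12pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsmath,amscd}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{coro}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathsf G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\Sd}{Sd}
\DeclareMathOperator{\diag}{diag}

\begin{document}

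\title[Schur multipliers of anisotropic groups]{Schur multipliers of anisotropic spin and unitary groups over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Schur multiplier of the spin group of every quadratic form in at least nine variables over a number field, and of the special unitary group of every hermitian form of that size over a quadratic extension. No isotropy is assumed. For a definite form over $\Q$ in at least seven variables the multiplier is $\bigoplus_{p\ \mathrm{odd}}\F_p^\times$.
\end{abstract}


\maketitle

\tableofcontents

\section{Introduction}

Let $\G$ be an absolutely almost simple, simply connected group over a number field $K$. When $\G(K)$ is perfect, its central extensions as an abstract group are classified by the Schur multiplier $H_2(\G(K),\Z)$. For split groups the multiplier was determined in \cite{Ste62,Moo68,Mat69}, and outside the symplectic series it is $K_2(K)$. Deodhar \cite{Deo78} carried the theory over to quasi-split groups. These works rest on presentations by root subgroups, which an anisotropic group does not have.

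For anisotropic groups the corresponding question in degree one is now understood. Kneser \cite{Kne56} proved that spin groups in at least five variables are projectively simple, and the Margulis--Platonov conjecture, which describes the normal subgroups of $\G(K)$ in general, has recently been proved in \cite{OAI26}. In degree two, the rational homology of $\G(K)$ was computed by Borel and Yang \cite{BY94}, and the extensions which come from \emph{topological} extensions of the adelic group are governed by the work of Prasad, Raghunathan and Rapinchuk \cite{PRag84,PR96}. These results give no upper bound for the torsion in $H_2(\G(K),\Z)$, so they leave open whether $\G(K)$ has many further central extensions. Over $\R$ the problem was solved for the compact classical groups by Sah and by Dupont, Parry and Sah \cite{Sah86,DPS88}. We know of no earlier computation for an anisotropic group over a number field.

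In this paper we solve the problem for the groups of quadratic and hermitian forms in at least nine variables. We do not solve it for all anisotropic groups: our argument says nothing about forms in at most six variables, forms over noncommutative division algebras, or exceptional groups.

\subsection{The main result}

Let $L$ be either $K$ (the \emph{orthogonal case}) or a quadratic field extension of $K$ (the \emph{unitary case}). Let $(V,h)$ be a nondegenerate hermitian space of dimension $n$ over $L$. In the orthogonal case this means a quadratic space. Put
\[
\G_V=\Spin(V)\ \text{ or }\ \SU(V)\ \text{ respectively},\qquad \Gamma_V=\G_V(K).
\]
Let $\Sigma$ be the set of real places of $K$ which do not split in $L$. In the orthogonal case these are all the real places. For $v\in\Sigma$ let $(p_v,q_v)$ be the signature of $V$ at $v$. When $n\geq 5$, the connected Lie group $\G_V(K_v)$ has the following fundamental group.
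\[
\begin{array}{c|cccc}
\min(p_v,q_v) & 0 & 1 & 2 & \geq 3\\ \hline
\text{orthogonal} & 0 & 0 & \Z & \Z/2\\
\text{unitary} & 0 & \Z & \Z & \Z
\end{array}
\]
Let $\varepsilon_v:\pi_1(\G_V(K_v))\to\Z/2$ be reduction modulo $2$, and let $\sgn_v:K_2(K)\to\Z/2$ be the Hilbert symbol at $v$. Write $\Pi_V=\prod_{v\in\Sigma}\pi_1(\G_V(K_v))$.

\begin{theo}\label{theo:main}
If $n\geq 9$, then
\begin{equation}\label{eq:main}
H_2(\Gamma_V,\Z)\cong\bigl\{(\xi,(\gamma_v))\in K_2(K)\times\Pi_V:\ \sgn_v(\xi)=\varepsilon_v(\gamma_v)\text{ for all }v\in\Sigma\bigr\}.
\end{equation}
The same holds if $n=8$ and no signature equals $(4,4)$, and if $n=7$ and $V$ is definite at every place of $\Sigma$.
\end{theo}

\subsection{Consequences}

The multiplier therefore depends on $V$ only through its signatures. Over $\Q$ it is completely explicit.

\begin{coro}\label{cor:Q}
Let $K=\Q$ and let $V$ be anisotropic of dimension at least $7$. Then
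\[
H_2(\Gamma_V,\Z)\cong\bigoplus_{p\ \mathrm{odd}}\F_p^\times .
\]
\end{coro}

In general, all but a finite part of the multiplier is detected locally.

\begin{coro}\label{cor:wild}
Under the hypotheses of Theorem~\ref{theo:main}, consider the classes in $H_2(\Gamma_V,\Z)$ which vanish in $\Pi_V$ and whose norm residue symbols are all trivial. They form a finite group, isomorphic to the wild kernel of $K_2(K)$.
\end{coro}

\subsection{Methodology}

We join $V$ to a hyperbolic space by adding one vector at a time. At each step we let the larger group act on a complex of tuples of vectors of fixed length, as Sah does in \cite{Sah86}.

If the new vector has the majority sign at every real place, then $H_2$ does not change. This is a homological stability statement of a familiar kind. For results of this type over fields and rings of arithmetic interest see Vogtmann \cite{Vog82} and Collinet \cite{Col11}. Such steps never turn a definite form into an indefinite one, however, and so they do not identify the stable group.

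The main step is to add a vector with the minority sign at one place $v$. Here we admit only tuples which span a Lorentzian subspace at $v$. We show that the complex of these rational tuples has the homology of a real quadric, and that its quotient by the group is acyclic. It follows that $H_2$ changes exactly as the fundamental group of the Lie group does. The closest precedent is the comparison of $\mathrm O(n)$ with $\mathrm O(n,1)$ over $\R$ in \cite{Sah86,BBD98}. To contract the quotient we raise the entries of Gram matrices to fractional powers, and return to $K$ by weak approximation. That such powers preserve the Lorentzian signature is taken from the theory of kernels of hyperbolic type \cite{MP19,Mon20}.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects the facts we need on forms and on equivariant homology. The two kinds of step are treated in Sections~\ref{sec:I} and~\ref{sec:II}. Section~\ref{sec:hyp} derives the hyperbolic case from the literature, and Section~\ref{sec:proof} completes the proofs.

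\section{Notation, conventions, and preliminaries}\label{sec:prelim}

Homology has coefficients in $\Z$, and groups of $K$-points carry the discrete topology.

\subsection{Forms}

A \emph{space} is a nondegenerate finite-dimensional hermitian space over $L$. We write $h(x)=h(x,x)\in K$, and $\langle a\rangle$ for a line with a generator of length $h(x)=a$. An element of $K^\times$, or a space, is \emph{positive} if it is positive, or positive definite, at every place of $\Sigma$. For $v\in\Sigma$ the algebra $L_v=L\otimes_KK_v$ is $\R$ or $\C$. By weak approximation, $L$ is dense in $\prod_{v\in\Sigma}L_v$ and $K$ is dense in $\prod_{v\in\Sigma}K_v$.

\begin{lem}\label{lem:embed}
Let $U$ and $W$ be spaces with $\dim W\geq\dim U+3$. Suppose that $p_v(U)\leq p_v(W)$ and $q_v(U)\leq q_v(W)$ for all $v\in\Sigma$. Then $U$ embeds isometrically in $W$.
\end{lem}

\begin{proof}
If $U=\langle a\rangle$, apply the Hasse--Minkowski theorem to $h$, viewed as a quadratic form over $K$. It has at least four variables, so it represents $a$ at every finite place, and it is hyperbolic at the real places outside $\Sigma$. In general, diagonalise $U$ and use induction.
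\end{proof}

\subsection{Groups}

If $V=U\perp W$, then $\Gamma_W$ is the subgroup of $\Gamma_V$ which fixes $U$ pointwise, and it commutes with $\Gamma_U$. In the orthogonal case, the image of $\Gamma_V$ in $\SO(V)$ is the kernel of the spinor norm $\theta$. We use two classical theorems.

\begin{enumerate}
\item[(F1)] If $\dim W\geq5$, then $\Gamma_W$ has no proper noncentral normal subgroup, and hence is perfect (\cite{Kne56}, \cite[Ch.~9]{PR94}).
\item[(F2)] In the orthogonal case, if $\dim W\geq3$, then $\theta(\SO(W))$ consists of the square classes which are positive at all real places where $W$ is definite \cite[101:8]{OM63}.
\end{enumerate}

\begin{lem}\label{lem:trans}
Let $a$ be positive, let $\dim W\geq4$, and let $p_v(W)\geq2$ for all $v\in\Sigma$. Then $\Gamma_W$ is transitive on $\{x\in W:h(x)=a\}$.
\end{lem}

\begin{proof}
Let $h(x)=h(y)=a$. Witt's theorem gives an isometry $g$ with $gx=y$. Composing with an isometry of $x^\perp$, we may assume that $\det g=1$. This finishes the unitary case. In the orthogonal case, $x^\perp$ and $W$ are definite at the same real places. By (F2) we may therefore also arrange that $\theta(g)=1$.
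\end{proof}

\subsection{Real places}\label{subsec:real}

For a connected Lie group $G$, the classifying space $BG$ is simply connected and $\pi_3(BG)=\pi_2(G)=0$. The Hurewicz theorem gives
\begin{equation}\label{eq:BG}
H_1(BG)=0,\qquad H_2(BG)=\pi_1(G),\qquad H_3(BG)=0.
\end{equation}
The inclusions $\Gamma_V\subset\G_V(K_v)$ thus induce a map $H_2(\Gamma_V)\to\Pi_V$, natural in $V$.

Let $V'=V\perp\langle a\rangle$ with $\dim V\geq5$, and let $v\in\Sigma$. The quotient $\G_{V'}(K_v)/\G_V(K_v)$ is a connected component of the real quadric $h(x)=a$. This quadric is homotopy equivalent to $S^{r-1}$, where
\begin{equation}\label{eq:r}
r=\begin{cases}[L:K]\,(p_v(V)+1)&\text{if $a>0$ at $v$},\\ [L:K]\,(q_v(V)+1)&\text{if $a<0$ at $v$}.\end{cases}
\end{equation}
In particular $\pi_1(\G_V(K_v))\to\pi_1(\G_{V'}(K_v))$ is surjective if $r\geq3$ and bijective if $r\geq4$.

\subsection{Equivariant homology}

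Let a group $\Gamma$ act on a semi-simplicial set $Z$, and let $H_*^\Gamma(Z)$ be the homology of $\Gamma$ with coefficients in the chain complex $C_*(Z)$. If the reduced homology of $Z$ vanishes in degrees at most $2$, then $H_2^\Gamma(Z)=H_2(\Gamma)$.

Suppose that $\Gamma$ is transitive on vertices, and fix a vertex $o$. For a vertex $x$, conjugation by an element which takes $x$ to $o$ gives a map between the homology groups of the stabilisers,
\[
j_x:H_2(\Gamma_x)\to H_2(\Gamma_o).
\]
It does not depend on the element chosen, since inner automorphisms act trivially on homology. We also write $j_x$ for the induced map on $H_2$ of any subgroup of $\Gamma_x$. Note that
\begin{equation}\label{eq:j}
j_x=j_y\text{ on }H_2(\Delta)\quad\text{if $\Delta\subset\Gamma_x$, and $y=\gamma x$ for some $\gamma$ which centralises $\Delta$}.
\end{equation}

\begin{lem}\label{lem:ss}
\hfill
\begin{enumerate}
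\item If the stabilisers of edges are perfect and $H_2(Z/\Gamma)=0$, then $H_2(\Gamma_o)\to H_2^\Gamma(Z)$ is surjective.
\item Suppose in addition that the stabilisers of $2$-simplices are perfect, that $H_3(Z/\Gamma)=0$, and that $j_x=j_y$ on $H_2$ of the stabiliser of each edge $(x,y)$. Then this map is bijective.
\end{enumerate}
\end{lem}

\begin{proof}
Use the spectral sequence $E^1_{s,t}=\bigoplus_{\sigma\in Z_s/\Gamma}H_t(\Gamma_\sigma)\Rightarrow H^\Gamma_{s+t}(Z)$ of \cite[Ch.~VII]{Bro82}. It has $E^1_{0,2}=H_2(\Gamma_o)$ and $E^2_{s,0}=H_s(Z/\Gamma)$. In (1) we have $E^1_{1,1}=E^2_{2,0}=0$. In (2), the differential $d^1:E^1_{1,2}\to E^1_{0,2}$ is made of the differences $j_y-j_x$, so it vanishes. The other differentials into this position start from $E^2_{2,1}=0$ and $E^3_{3,0}=0$.
\end{proof}

\section{Adding a vector I: positive length}\label{sec:I}

In this section $a$ is positive and $V'=V\perp Lo$ with $h(o)=a$. Put $X=\{x\in V':h(x)=a\}$. Let $Z_k$ be the set of tuples in $X^{k+1}$ whose Gram matrix has all principal minors nonzero. Faces are given by omitting an entry. The group $\Gamma=\Gamma_{V'}$ acts on $Z$. The stabiliser of $\sigma\in Z_k$ is $\Gamma_{\sigma^\perp}$, and
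\begin{equation}\label{eq:perp}
\dim\sigma^\perp=\dim V'-k-1,\qquad p_v(\sigma^\perp)\geq p_v(V')-k-1.
\end{equation}

\begin{lem}\label{lem:acyclicI}
Let $m\in\{2,3\}$. Suppose that $\dim V'\geq m+5$ and $p_v(V')\geq m+2$ for all $v\in\Sigma$. Then $\Gamma$ is transitive on $Z_0$, and the stabilisers of simplices of dimension less than $m$ are perfect. Both $Z$ and $Z/\Gamma$ have zero reduced homology in degrees at most $m$.
\end{lem}

\begin{proof}
The first two claims follow from Lemma~\ref{lem:trans}, (F1) and \eqref{eq:perp}. By Lemma~\ref{lem:embed}, every simplex $\sigma$ of dimension at most $m$ is orthogonal to some $e\in X$.

The affine quadric $h(x)=a$ over $K$ is geometrically irreducible and has a rational point, so $X$ is Zariski dense in it. The Gram determinant of $(x,\sigma)$ is a regular function of $x$ on this quadric, and is nonzero at $x=e$. Hence for finitely many such $\sigma$ there is one $x\in X$ for which all the $(x,\sigma)$ are simplices. Every reduced cycle of $Z$ of degree at most $m$ is therefore the boundary of a cone.

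For each orbit $[\sigma]$ of dimension at most $m$, choose a representative $\sigma$ and a vector $e\in X\cap\sigma^\perp$, and put $s[\sigma]=[(e,\sigma)]$. In dimensions less than $m$ this orbit is independent of the choices, by Lemma~\ref{lem:trans} applied to $\sigma^\perp$. It follows that $\partial s+s\partial$ is the identity on $C_k(Z/\Gamma)$ for $1\leq k\leq m$.
\end{proof}

Lemma~\ref{lem:ss}(1) and the case $m=2$ give the following.

\begin{coro}\label{cor:surj}
Let $W$ be a space with $\dim W\geq7$ and $p_v(W)\geq4$ for all $v\in\Sigma$. If $e\in W$ has positive length, then $H_2(\Gamma_{e^\perp})\to H_2(\Gamma_W)$ is surjective.
\end{coro}

Call a space $V$ \emph{large} if $\dim V\geq8$ and $p_v(V)\geq5$ for all $v\in\Sigma$. Every space which contains a large space is large.

\begin{prop}\label{prop:I}
Suppose that $V$ is large, or that $V$ is positive of dimension $7$. Then $H_2(\Gamma_V)\to H_2(\Gamma_{V'})$ and $\Pi_V\to\Pi_{V'}$ are isomorphisms.
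\end{prop}

\begin{proof}
The claim on $\Pi_V$ follows from \eqref{eq:r}. Lemma~\ref{lem:acyclicI} applies with $m=3$. By Lemma~\ref{lem:ss}(2), it remains to show that $j_x=j_y$ on $H_2(\Gamma_W)$ whenever $(x,y)$ is an edge and $W=\{x,y\}^\perp$.

Let $V$ be large. Choose $e\in X\cap W$ and put $W'=W\cap e^\perp$. By Corollary~\ref{cor:surj} it suffices to prove the equality on $H_2(\Gamma_{W'})$. Suppose first that $x\perp y$. The cyclic permutation of $x,y,e$ is an isometry of their span $U$, of determinant $1$. It has order $3$, so in the orthogonal case its spinor norm is trivial. It thus comes from an element of $\Gamma_U$, which centralises $\Gamma_{W'}$, and \eqref{eq:j} gives the claim. For a general edge we apply this case to $(x,e)$ and $(y,e)$, and obtain $j_x=j_e=j_y$ on $H_2(\Gamma_{W'})$.

Now let $V$ be positive of dimension $7$. The full isometry group of $V$ acts on $\Gamma_V$, and is generated by isometries which fix a nondegenerate hyperplane $e^\perp$ pointwise. Such an isometry acts trivially on $\Gamma_{e^\perp}$, and hence on $H_2(\Gamma_V)$ by Corollary~\ref{cor:surj}. So $j_x$ may be computed with any isometry of $V'$ which takes $x$ to $o$. By Witt's theorem there is an isometry which takes $x$ to $y$ and is the identity on $W$. Hence $j_x=j_y$ on $H_2(\Gamma_W)$.
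\end{proof}

\section{Adding a vector II: negative length at one place}\label{sec:II}

Throughout this section $V$ is large and $v\in\Sigma$ is fixed. The letter $w$ denotes a place in $\Sigma\setminus\{v\}$. Let $a\in K^\times$ be negative at $v$ and positive at every $w$, and let $V'=V\perp Lo$ with $h(o)=a$.

\begin{prop}\label{prop:II}
The natural map $H_2(\Gamma_V)\to H_2(\Gamma_{V'})\times_{\Pi_{V'}}\Pi_V$ is an isomorphism.
\end{prop}

\subsection{The complex of Lorentzian tuples}

Put $V_N=V\perp\langle1\rangle^N$ and $V'_N=V'\perp\langle1\rangle^N$, and let
\[
\Gamma=\bigcup_N\Gamma_{V_N},\qquad \Gamma'=\bigcup_N\Gamma_{V'_N}.
\]
By Proposition~\ref{prop:I} we have $H_2(\Gamma)=H_2(\Gamma_V)$. Let $\cX_N$ be the connected component of $o$ in the real quadric $\{x\in V'_N\otimes_KK_v:h(x)=a\}$, and let $\cX=\bigcup_N\cX_N$. Singular chains on $\cX$ are understood to lie in some $\cX_N$. Let $X\subset\cX$ be the set of $K$-rational points. It is stable under $\Gamma'$, and $X\cap\cX_N$ is dense in $\cX_N$ by stereographic projection from $o$.

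The \emph{Gram matrix} of a tuple $(x_i)$ in $\cX$ will now mean the normalised matrix $C=(h(x_i,x_l)/a)$. Its diagonal entries are $1$.

\begin{defn}
A hermitian matrix over $L_v$ with unit diagonal is \emph{Lorentzian} if its entries have positive real part, it is nonsingular, and it has exactly one positive eigenvalue. A tuple in $X$, with repetitions allowed, is \emph{admissible} if the Gram matrix of its distinct entries is Lorentzian at $v$ and positive definite at every $w$.
\end{defn}

In a hermitian space of signature $(1,k)$, every subspace which contains a vector of positive length is nondegenerate. Thus principal submatrices of Lorentzian matrices are Lorentzian, and the admissible tuples form a semi-simplicial set $Z$ with an action of $\Gamma'$. Let $\cA$ be the semi-simplicial set of their Gram matrices.

The following operation is the reason for letting $N$ grow. Let $c\in K$ satisfy
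\begin{equation}\label{eq:c}
c>1\text{ at }v,\qquad 0<c<1\text{ at every }w.
\end{equation}
Then $a(1-c^2)$ is positive. Given finitely many $x_i\in X\cap V'_N$, Lemma~\ref{lem:embed} provides mutually orthogonal vectors $e_i$ of this length in the later copies of $\langle1\rangle$. We call
\[
x_i'=cx_i+e_i\in X
\]
the \emph{pushes} of the $x_i$. If $(x_i)$ has Gram matrix $C$, then $(x'_i)$ has Gram matrix $c^2C+(1-c^2)I$. Moreover,
\begin{equation}\label{eq:push}
\text{if $(x_i)$ is admissible, then so is every tuple formed from the $x_i$ and the $x_i'$.}
\end{equation}
Indeed, the distinct vectors among these are linearly independent. They lie in a space which has one negative direction at $v$ and none at any $w$, and their normalised inner products have positive real part at $v$.

\begin{lem}\label{lem:orbits}
\hfill
\begin{enumerate}
\item A hermitian matrix over $L$ with unit diagonal belongs to $\cA$ if it is Lorentzian at $v$ and positive definite at every $w$.
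\item We have $Z/\Gamma'=\cA$, all stabilisers are perfect, and the stabiliser of $o$ is $\Gamma$.
\item For every edge $(x,y)$ we have $j_x=j_y$ on $H_2$ of its stabiliser.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $C$ be such a matrix. By Lemma~\ref{lem:embed}, the space with matrix $aC$ embeds in some $V'_N$. The real quadric is connected unless $L=K$ and $q_v(V)=0$, when it is a hyperboloid of two sheets. In that case the basis vectors lie on one sheet, because the entries of $C$ are positive at $v$. We change all their signs if necessary.

(2) Take two admissible tuples with the same Gram matrix. They have the same repetitions, since $x_i=x_l$ if and only if $c_{il}=1$. By Witt's theorem, an isometry $g$ of some $V'_N$ takes the first tuple to the second. Let $W$ be the orthogonal complement of the first in $V'_N$, with $N$ large. Composing with an isometry of $W$, we may assume that $\det g=1$.

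In the orthogonal case we must also correct $\theta(g)$. By (F2) it suffices that $\theta(g)$ be positive wherever $W$ is definite. At such a place either $V'_N$ is definite too, or the place is $v$ and $q_v(V)=0$. In the latter case $g$ preserves each sheet of the hyperboloid. So in both cases $g$ lies in the identity component of the real orthogonal group, and $\theta(g)>0$. Finally, the stabilisers are increasing unions of groups $\Gamma_W$, and are perfect by (F1).

(3) We may assume that $x\neq y$. Let $P$ be their span. A given homology class comes from $\Gamma_W$, where $W$ is the complement of $P$ in some $V'_N$. Let $U$ be the sum of the next four copies of $\langle1\rangle$. By \eqref{eq:j}, it suffices to find an element of $\Gamma_{P\perp U}$ which takes $x$ to $y$. In the unitary case, take an isometry of $P$ which does so and correct its determinant on $U$. In the orthogonal case, put $t=h(x,y)/a$. Then $t>1$ at $v$ and $|t|<1$ at every $w$, so $h(x-y)=2a(1-t)$ is positive. Choose $u\in U$ with $h(u)=h(x-y)$. The product of the reflections in $x-y$ and $u$ takes $x$ to $y$ and has trivial spinor norm.
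\end{proof}

\subsection{The complex of Gram matrices}

The next lemma is known \cite{MP19,Mon20}. We include its short proof. Powers are taken with the principal branch.

\begin{lem}\label{lem:power}
Let $y_0,\dots,y_k$ be vectors of length $1$ in a real or complex hermitian space of signature $(1,m)$. Suppose that all $c_{il}=(y_i,y_l)$ have positive real part. Then for $0\leq\tau\leq1$ the matrix $(c_{il}^\tau)$ has at most one positive eigenvalue.
\end{lem}

\begin{proof}
Write $y_i=\lambda_i(y_0+z_i)$ with $\lambda_i=c_{i0}$ and $z_i\perp y_0$. The matrix with entries $g_{il}=-(z_i,z_l)$ is positive semidefinite, $|g_{il}|<1$, and $c_{il}=\lambda_i\bar\lambda_l(1-g_{il})$. The four numbers $c_{il}$, $\lambda_i$, $\bar\lambda_l$, $1-g_{il}$ have arguments in $(-\pi/2,\pi/2)$. The argument of the first is therefore exactly the sum of the other three. Hence
\[
c_{il}^\tau=\lambda_i^\tau\,\overline{\lambda_l^\tau}\Bigl(1-\sum_{s\geq1}b_s\,g_{il}^s\Bigr),\qquad b_s=(-1)^{s-1}\binom{\tau}{s}\geq0.
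\]
Each matrix $(g_{il}^s)$ is positive semidefinite by Schur's product theorem. So $(c_{il}^\tau)$ is a matrix of rank one minus a positive semidefinite matrix.
\end{proof}

\begin{lem}\label{lem:A}
We have $H_k(\cA)=0$ for all $k\geq1$.
\end{lem}

\begin{proof}
Let $\cA'\subset\cA$ be a finite set of simplices which is closed under faces. We show that its inclusion is zero on homology in positive degrees. Let $E\subset L$ be the finite set of entries of the matrices in $\cA'$.

For a function $\phi:E\to L$ and $C=(c_{il})\in\cA'_k$, let $\phi(C)$ be the hermitian matrix with unit diagonal and entries $\phi(c_{il})$ for $i<l$. Now take functions $\phi,\mu,\psi:E\to L$ and $0\leq j\leq k$. Let $P_j(C)$ be the hermitian matrix with unit diagonal, indexed by $0,\dots,j,j',\dots,k'$, whose entries above the diagonal are
\[
\phi(c_{il})\text{ in position }(i,l),\qquad \mu(c_{il})\text{ in position }(i,l'),\qquad \psi(c_{il})\text{ in position }(i',l').
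\]
Call $(\phi,\mu,\psi)$ a \emph{step} if all the $P_j(C)$ lie in $\cA$. In that case $\phi$ and $\psi$ define chain maps $C_*(\cA')\to C_*(\cA)$, and the usual prism identities show that $\sum_j(-1)^jP_j$ is a chain homotopy between them.

Fix $c$ as in \eqref{eq:c}. The triple $(z\mapsto z,\ z\mapsto cz,\ z\mapsto c^2z)$ is a step. Indeed, if $C$ is the Gram matrix of $(x_i)$, then $P_j(C)$ is the Gram matrix of $(x_0,\dots,x_j,x'_j,\dots,x'_k)$, with one vector $e_i$ for each index $i$, and \eqref{eq:push} applies.

Next we deform $z\mapsto c^2z$ to a constant. For $0\leq t\leq1$ put
\[
f_{v,t}(z)=c^2z^{1-t}\in L_v,\qquad f_{w,t}(z)=(1-t)c^2z\in L_w\qquad(z\in E).
\]
Let $\widetilde C=(\tilde c_{il})$ be obtained from $C$ by repeating the index $j$. If we take $\phi=\mu=\psi=f_{w,t}$, then $P_j(C)$ becomes $s\widetilde C+(1-s)I$ with $0\leq s=(1-t)c^2<1$. This is positive definite. If we take $\phi=\mu=\psi=f_{v,t}$, then $P_j(C)$ becomes
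\[
c^2\bigl(\tilde c_{il}^{\,1-t}\bigr)-(c^2-1)I.
\]
By Lemma~\ref{lem:power}, all but at most one of its eigenvalues are negative. It has unit diagonal and its entries have positive real part, so it is Lorentzian.

These are finitely many open conditions, and $[0,1]$ is compact. By Lemma~\ref{lem:orbits}(1), there is thus $\eta>0$ with the following property: any three functions $E\to L$ which, for a single $t$, are within $\eta$ of $f_{u,t}$ at every $u\in\Sigma$ form a step. Choose a fine partition $0=t_0<\dots<t_m=1$. By weak approximation, choose $\phi_i:E\to L$ very close to $f_{u,t_i}$ at every $u\in\Sigma$. Then each $(\phi_i,\phi_i,\phi_{i+1})$ is a step. We may take $\phi_0(z)=c^2z$, and we may take $\phi_m$ to be a constant $b\in K$ with $b>1$ at $v$ and $0<b<1$ at every $w$.

The inclusion of $\cA'$ is therefore chain homotopic to $\phi_m$. The matrices with all off-diagonal entries equal to $b$ lie in $\cA$, by Lemma~\ref{lem:orbits}(1). They form a semi-simplicial set with one simplex in each dimension, which has no homology in positive degrees, and $\phi_m$ factors through it.
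\end{proof}

\subsection{Comparison with the real quadric}

Let $(x_0,\dots,x_k)$ be a tuple in $\cX$ whose Gram matrix has entries of positive real part. Every convex combination $x$ of the $x_i$ satisfies $h(x)/a>0$. Dividing by $\sqrt{h(x)/a}$, we obtain a singular simplex $\st(x_0,\dots,x_k)$ in $\cX$. This defines a $\Gamma'$-equivariant chain map from $C_*(Z)$ to the singular chains on $\cX$.

\begin{lem}\label{lem:B}
The map $\st:H_*(Z)\to H_*(\cX)$ is an isomorphism.
\end{lem}

\begin{proof}
Call a tuple in $\cX$ \emph{acceptable} if the Gram matrix $C$ of its distinct entries makes $2C-I$ Lorentzian. There are two sources of such tuples.

\begin{enumerate}
\item[(i)] A tuple of bounded length and sufficiently small diameter, in a fixed compact subset of some $\cX_N$, is acceptable. Indeed, all entries of $C$ are then close to $1$.
\item[(ii)] A tuple in the image of $\st(\sigma)$, with $\sigma\in Z$, is acceptable. Indeed, $C$ then has entries of positive real part and at most one positive eigenvalue.
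\end{enumerate}

Let $y$ be a finite chain of acceptable tuples. We turn it into a chain $y'$ in $Z$ as follows. First move the vertices which are not in $X$ slightly, to points of $X$, keeping distinct vertices distinct. The tuples remain acceptable. Then choose $c\in K$ close to $\sqrt2$ at $v$, and positive and close to $0$ at every $w$. Replace each vertex $x$ by its push $x'=cx+e_x$. For each of the finitely many Gram matrices $C$ of distinct entries which occur, $c^2C+(1-c^2)I$ is Lorentzian at $v$ and positive definite at every $w$. So the resulting chain $y'$ lies in $C_*(Z)$. The construction is induced by a map on vertices, and hence commutes with $\partial$.

For a singular simplex $\beta$ let $\ver(\beta)$ be its tuple of vertices. This also commutes with $\partial$, and $\ver\circ\st$ is the identity.

\emph{Injectivity.} Let $z$ be a cycle in $Z$ with $\st(z)=\partial b$. Let $\Sd$ be barycentric subdivision, and let $T_m$ be the standard chain homotopy with $\partial T_m+T_m\partial=1-\Sd^m$ \cite[\S2.1]{Hat02}. The chain $T_m\beta$ is supported in the image of $\beta$. Put
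\[
y=\ver\bigl(T_m\st(z)+\Sd^mb\bigr),
\]
so that $\partial y=z$. For large $m$ the chain $y$ consists of acceptable tuples, by (i) and (ii). Hence $\partial y'=z'$ in $C_*(Z)$, where $z'$ is obtained by pushing the vertices of $z$. By \eqref{eq:push}, the prisms $(x_0,\dots,x_j,x'_j,\dots,x'_k)$ over the simplices of $z$ lie in $Z$. So $z$ is homologous to $z'$, and is a boundary.

\emph{Surjectivity.} Let $b$ be a singular cycle. After subdivision we may assume that its simplices have very small images. Let $y$ be $\ver(b)$ with its vertices moved slightly into $X$. Linear interpolation followed by normalisation deforms each simplex of $b$ to the corresponding simplex of $\st(y)$, compatibly with faces. So $b$ is homologous to $\st(y)$. Now let each vertex move along $cx+se_x$, for $0\leq s\leq1$. On a fixed convex combination of the vertices of a simplex, $h/a$ decreases with $s$, and it is still positive at $s=1$. After normalisation we obtain a deformation of $\st(y)$ to $\st(y')$, again compatible with faces. Thus $b$ is homologous to $\st(y')$.
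\end{proof}

\subsection{Proof of Proposition~\ref{prop:II}}

Write $G_N=\G_{V_N}(K_v)$, $G'_N=\G_{V'_N}(K_v)$ and $\Gamma'_N=\Gamma_{V'_N}$. Then $\cX_N=G'_N/G_N$. Let
\[
Y_N=E\Gamma'_N\times_{\Gamma'_N}\cX_N .
\]
Lemmas~\ref{lem:ss}, \ref{lem:orbits} and~\ref{lem:A} give $H_2(\Gamma)\cong H_2^{\Gamma'}(Z)$. Together with Lemma~\ref{lem:B}, this shows that the point $o$ induces an isomorphism
\begin{equation}\label{eq:colim}
H_2(\Gamma_V)=H_2(\Gamma)\ \xrightarrow{\ \sim\ }\ \varinjlim_N H_2(Y_N).
\end{equation}
The fibration $Y_N\to B\Gamma'_N$ is the pull-back of $BG_N\to BG'_N$. We claim that
\begin{equation}\label{eq:fibre}
H_2(Y_N)\ \xrightarrow{\ \sim\ }\ H_2(\Gamma'_N)\times_{\pi_1(G'_N)}\pi_1(G_N).
\end{equation}

Let $r$ be as in \eqref{eq:r}. If $r=1$, then $\cX_N$ is contractible, and the claim is clear. Let $r\geq2$. Both fibrations have fibre homotopy equivalent to $S^{r-1}$, and they are orientable because $BG'_N$ is simply connected. By the Thom isomorphism, their relative homology groups in degree $k$ are $H_{k-r}(\Gamma'_N)$ and $H_{k-r}(BG'_N)$. For $k\leq3$ these agree, since $k-r\leq1$ and $H_1$ vanishes on both sides. Call the common group $R_k$. Using \eqref{eq:BG}, we obtain a commutative diagram with exact rows
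\[
\begin{CD}
H_3(\Gamma'_N) @>>> R_3 @>>> H_2(Y_N) @>>> H_2(\Gamma'_N) @>>> R_2\\
@VVV @| @VVV @VVV @|\\
0 @>>> R_3 @>>> \pi_1(G_N) @>>> \pi_1(G'_N) @>>> R_2.
\end{CD}
\]
An element of the kernel of \eqref{eq:fibre} comes from $R_3$, and it vanishes because $R_3$ injects into $\pi_1(G_N)$. Conversely, let $(\xi,\gamma)$ lie in the fibre product. Then $\xi$ maps to zero in $R_2$, so it lifts to $H_2(Y_N)$. Correcting the lift by an element of $R_3$, we may arrange that it maps to $\gamma$. This proves \eqref{eq:fibre}.

By Proposition~\ref{prop:I}, the right side of \eqref{eq:fibre} does not depend on $N$. At the places $w$ the fundamental groups for $V$ and $V'$ agree, by Section~\ref{subsec:real}. The right side is therefore $H_2(\Gamma_{V'})\times_{\Pi_{V'}}\Pi_V$, and \eqref{eq:colim} completes the proof. \qed

\section{Hyperbolic forms}\label{sec:hyp}

Let $\cH$ be the hyperbolic plane over $L$. We use the following results on split and quasi-split groups.

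\begin{enumerate}
\item[(F3)] For a split simply connected group $\G$ of type $D_m$ with $m\geq4$, or of type $A_m$ with $m\geq2$, we have $H_2(\G(K))=K_2(K)$. At a real place $v$, the map to $\pi_1(\G(K_v))=\Z/2$ is $\sgn_v$. A root subgroup $\SL_2$ induces the standard surjection $H_2(\SL_2(K))\to K_2(K)$ \cite{Ste62,Moo68,Mat69}.
\item[(F4)] In the unitary case, the long root subgroup $\SL_2=\SU(\cH)$ of the quasi-split group $\SU(\cH^m)$ induces a surjection on $H_2$ of $K$-points \cite{Deo78}.
\item[(F5)] We have $H_2(\SL_2(K))=K_2(K)\times_{I^2/I^3}I^2$, where $I$ is the fundamental ideal of the Witt ring of $K$ \cite{Sus87}. At a real place $v$, the map to $\pi_1(\SL_2(K_v))=\Z$ is, up to sign, one quarter of the signature \cite{Moo68}.
\end{enumerate}

The signatures identify $I^3$ with $\bigoplus_{v\text{ real}}8\Z$, by the Hasse--Minkowski theorem. So (F5) says that
\begin{equation}\label{eq:SL2}
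H_2(\SL_2(K))=\Bigl\{(\xi,(n_v))\in K_2(K)\times\prod_{v\text{ real}}\Z:\ \sgn_v(\xi)\equiv n_v\bmod2\Bigr\}.
\end{equation}

\begin{prop}\label{prop:hyp}
For $V=\cH^m$ with $m\geq5$ there is an isomorphism \eqref{eq:main}, under which the natural map to $\Pi_V$ is the second projection.
\end{prop}

\begin{proof}
In the orthogonal case this is (F3). In the unitary case, let $J$ be the kernel of the surjection $H_2(\SL_2(K))\to H_2(\Gamma_V)$ of (F4). For $v\in\Sigma$, the inclusion $\SU(1,1)\subset\SU(m,m)$ is an isomorphism on $\pi_1$. It therefore suffices to show that, in the coordinates \eqref{eq:SL2},
\[
J=\{(0,(n_v)):\ n_v=0\text{ for }v\in\Sigma,\ \ n_v\text{ even for }v\notin\Sigma\}.
\]

Elements of $J$ have $n_v=0$ for $v\in\Sigma$, by the remark on $\pi_1$. Viewing $h$ as a quadratic form over $K$ maps $\SU(V)$ to the split group $\Spin_{4m}$. The subgroup $\SU(\cH)$ goes to one factor of $\Spin_4=\SL_2\times\SL_2$, which is a root subgroup. By (F3), elements of $J$ have $\xi=0$. This proves one inclusion.

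For the other, let $v$ be a real place which splits in $L$. Choose $\lambda\in L^\times$ whose norm $t$ is negative at $v$ and positive at all other real places. The isometry $\diag(\lambda,\bar\lambda^{-1})$ of $\cH$ acts on $\SL_2(K)$ as conjugation by $\diag(t,1)$. This fixes $\xi$, because it is the restriction of an inner automorphism of $\SL_3(K)$. It changes the sign of $n_v$ and fixes the other coordinates. On the other hand, the isometry extends to an element of $\Gamma_V$, so it acts trivially on $H_2(\Gamma_V)$. Apply it to a class with $n_v=1$ and subtract. We find that $J$ contains the element with $n_v=2$ and all other coordinates zero.
\end{proof}

\section{The Schur multiplier}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Multiplying $h$ by an element of $K^\times$ does not change $\G_V$. We may thus assume that $p_v\geq q_v$ for all $v\in\Sigma$. Then $V$ is large, or positive of dimension $7$. In the second case, Proposition~\ref{prop:I} allows us to replace $V$ by the large space $V\perp\langle1\rangle$.

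Choose $m\geq5$ with $m\geq q_v$ for all $v\in\Sigma$. Add to $V$, one at a time, lines which are negative at exactly one place of $\Sigma$, until the resulting space $W$ has $q_v(W)=m$ for all $v\in\Sigma$. Repeated use of Proposition~\ref{prop:II} gives
\begin{equation}\label{eq:last}
H_2(\Gamma_V)\cong H_2(\Gamma_W)\times_{\Pi_W}\Pi_V .
\end{equation}
By Lemma~\ref{lem:embed}, the space $W$ embeds in $\cH^m\perp\langle1\rangle^N$ for large $N$. Its orthogonal complement is positive, since both spaces have $m$ negative directions at each $v\in\Sigma$. By Proposition~\ref{prop:I}, the map $H_2(\Gamma_W)\to\Pi_W$ is therefore isomorphic to $H_2(\Gamma_{\cH^m})\to\Pi_{\cH^m}$. Proposition~\ref{prop:hyp} then shows that
\[
H_2(\Gamma_W)\cong K_2(K)\times_{(\Z/2)^\Sigma}\Pi_W .
\]
Substituting this in \eqref{eq:last} gives $H_2(\Gamma_V)\cong K_2(K)\times_{(\Z/2)^\Sigma}\Pi_V$.

It remains to check that the composite $\pi_1(\G_V(K_v))\to\pi_1(\G_W(K_v))\to\Z/2$ is $\varepsilon_v$. There is nothing to prove if $\pi_1(\G_V(K_v))=0$. Otherwise every step from $V$ to $W$ has $r\geq3$ in \eqref{eq:r}. So the composite is surjective, and $\varepsilon_v$ is the only surjection from this cyclic group to $\Z/2$.
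\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Q}]
By the Hasse--Minkowski theorem, $\Sigma=\{\infty\}$ and $V$ is definite. So $\Pi_V=0$, and $H_2(\Gamma_V)$ is the kernel of $\sgn_\infty$ on $K_2(\Q)$. By Tate's theorem \cite[\S11]{Mil71}, the tame symbols map $K_2(\Q)$ onto $\bigoplus_{p\ \mathrm{odd}}\F_p^\times$, with kernel of order $2$ generated by $\{-1,-1\}$. This symbol is nontrivial at the real place, and the result follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wild}]
Under \eqref{eq:main}, the classes in question are the pairs $(\xi,0)$ such that $\xi$ has trivial norm residue symbol at every finite and real place. By definition these $\xi$ form the wild kernel of $K_2(K)$, which is finite by Garland's theorem \cite{Gar71}.
\end{proof}

\end{document}
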